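\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\sign}{sign}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{On the number of peaks in the mixed $p$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the growth rate of the number of peaks near the maximal energy of the Ising mixed $p$-spin model. Let $\gamma$ be the zero temperature Parisi order parameter, and let $q$ be a continuity point with $\gamma(q)>0$. We show that the largest family of configurations within $\Delta$ of the maximal energy and with pairwise overlaps at most $q$ has size $\exp((\gamma(q)+o(1))\Delta)$, throughout the range $1\ll\Delta\ll N$. This holds for every mixture and external field, including the Sherrington--Kirkpatrick model. It improves the theorem of Chen--Handschy--Lerman, which treats even mixtures and windows of order $N$, with an unspecified rate. In particular, nearly orthogonal peaks appear within a bounded distance of the maximal energy when the field vanishes. We also show that the energy gap between the two highest peaks is asymptotically exponential with rate $\gamma(q)$.
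\end{abstract}

\tableofcontents

\section{Introduction}

The Hamiltonian of a mean field spin glass is expected to have many distant peaks of almost the same height. The replica method makes this quantitative. It predicts that the energy differences between the highest peaks remain bounded as the system grows, and that the number of clusters at overlap $q$ increases exponentially with the depth, at a rate given by the Parisi order parameter at $q$; see M\'ezard--Parisi--Virasoro \cite{MPV}.

For the Sherrington--Kirkpatrick (SK) model, Chatterjee \cite{Ch} found a logarithmic number of nearly orthogonal peaks and Ding--Eldan--Zhai \cite{DEZ} found a polynomial number. Chen--Handschy--Lerman \cite{CHL} obtained exponentially many for every even mixture. Eldan \cite{El} later proved the related chaos property for mixtures with odd terms. Spherical models were treated by Auffinger--Chen \cite{AC2}, and the organization of near maximizers around TAP states by Chen--Panchenko--Subag \cite{CPS}. All of these works allow energy errors that diverge with $N$. On the bounded scale, Subag--Zeitouni \cite{SZ} identified the extremal process of the spherical pure $p$-spin model. Recently, Aronow--Lopatto \cite{AL} identified the overlap array of every even Ising mixture at fixed positive temperature, a result about finitely many Gibbs samples.

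The goal of this paper is to prove the predicted growth rate for all Ising mixtures, in all energy windows from a large constant up to a small multiple of $N$.

\subsection{The mixed $p$-spin model}

For $\sigma\in\Sigma_N=\{-1,+1\}^N$, let
$$
H_N(\sigma)=\sum_{p\ge2}c_pH_{N,p}(\sigma),\qquad
H_{N,p}(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p\le N}g_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
$$
with i.i.d.\ standard Gaussian coefficients and $0<\sum_p2^pc_p^2<\infty$. The covariance is $N\xi(R(\sigma,\tau))$, where $\xi(s)=\sum_pc_p^2s^p$ and $R(\sigma,\tau)=N^{-1}\sum_i\sigma_i\tau_i$. For $h\ge0$, set
$$
H_N^h(\sigma)=H_N(\sigma)+hNm_N(\sigma),\qquad m_N(\sigma)=\frac1N\sum_i\sigma_i,\qquad
M(h)=\lim_{N\to\infty}\frac{\max H_N^h}{N},
$$
and $E(h)=M(h)-hM'(h)$. Let $\mu_h$ be the zero temperature Parisi measure on $[0,1)$, recalled in Section \ref{s2}. Write $\gamma_h(s)=\mu_h([0,s])$ and $q_h=\min\operatorname{supp}\mu_h$. One has $q_0=0$, and $0<q_h<1$ for $h>0$.

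\subsection{Energy landscape}

For even $\xi$ and fixed $\delta>0$, \cite[Theorem 1]{CHL} produces $e^{N/K}$ configurations whose energies $H_N/N$, magnetizations and pairwise overlaps are within $\delta$ of $E(h)$, $M'(h)$ and $q_h$. These are near maximizers of $H_N^h$, and the constant $K$ is not determined.

To account for the spin flip symmetry, put $Q=|R|$ if $\xi$ is even and $Q=R$ otherwise. Let $\cN_N(\Delta,q)$ be the largest size of a subset of $\{H_N^h\ge\max H_N^h-\Delta\}$ in which distinct elements satisfy $Q(\sigma,\tau)\le q$. Note that $\Delta$ is not normalized by $N$. Our main result is the following.

\begin{theorem}\label{t1}
Fix any $\xi$, $h\ge0$, $q\in[q_h,1)$ and $\eps>0$. There exist $\eta,K>0$ such that for all $N\ge1$ and $0\le\Delta\le\eta N$, with probability at least $1-Ke^{-\Delta/K}$,
$$
\bigl(\mu_h([0,q))-\eps\bigr)\Delta\le\log\cN_N(\Delta,q)\le\bigl(\mu_h([0,q])+\eps\bigr)\Delta .
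$$
\end{theorem}

Thus, unless $q$ is an atom of $\mu_h$, we have $\Delta^{-1}\log\cN_N(\Delta,q)\to\gamma_h(q)$ in probability whenever $\Delta\to\infty$ and $\Delta/N\to0$. The same rate is attained by the equidistant families of \cite{CHL}.

\begin{theorem}\label{t2}
Fix any $\xi$, $h\ge0$, $\delta\in(0,1-q_h)$ and $\eps>0$. There exist $\eta,K>0$ such that for all $N\ge1$ and $0\le\Delta\le\eta N$, with probability at least $1-Ke^{-\Delta/K}$, some set $\mathcal S\subset\Sigma_N$ satisfies:
\begin{itemize}
\item[$(i)$] $\log|\mathcal S|\ge(\mu_h([0,q_h+\delta))-\eps)\Delta$.
\item[$(ii)$] $H_N^h(\sigma)\ge\max H_N^h-\Delta$ for all $\sigma\in\mathcal S$.
\item[$(iii)$] $|H_N(\sigma)/N-E(h)|<\delta$ and $|m_N(\sigma)-M'(h)|<\delta$ for all $\sigma\in\mathcal S$.
\item[$(iv)$] $|R(\sigma,\tau)-q_h|<\delta$ for all distinct $\sigma,\tau\in\mathcal S$.
\end{itemize}
\end{theorem}

Since $\mu_h([0,q_h+\delta))>0$, the choice $\Delta=\eta N$ recovers \cite[Theorem 1]{CHL} and extends it to mixtures with odd terms. By Theorem \ref{t1}, the rate in $(i)$ is optimal for all but countably many $\delta$. At the other end, take $h=0$ and $\Delta$ a large constant. We then obtain any prescribed number of nearly orthogonal configurations within $O(1)$ of the maximal energy, with probability close to one.

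\subsection{The gap between peaks}

The window cannot be made smaller than order one. Let $\sigma^*$ maximize $H_N^h$.

\begin{theorem}\label{t3}
If $q\in(q_h,1)$ is not an atom of $\mu_h$, then
$H_N^h(\sigma^*)-\max\{H_N^h(\tau):Q(\sigma^*,\tau)\le q\}$
converges in law to an exponential variable with rate $\gamma_h(q)$.
\end{theorem}

\subsection{Main ideas of proofs}

Given a function $b$, we construct a transformation of the disorder that raises each competitor $\tau$ of a near maximizer $\sigma$ by about $\Delta b(Q(\sigma,\tau))$. It multiplies the Gaussian measure by about $\exp(\Delta\int b\,d\mu_h)$. If this factor is large, the images of the events $\{\sigma^*=\sigma\}$ must overlap many times, and each preimage provides a peak. The opposite shift gives an upper bound.

Translations of the disorder only produce combinations of the monomials in $\xi$, so in the SK model they only give multiples of $1-s^2$. To obtain every $b$, we use the rare sites whose couplings have a very large component in a direction determined by $\sigma$. On most of these sites, the spin of any near maximizer $\tau$ records whether $R(\sigma,\tau)$ exceeds a chosen threshold. Adding a field there shifts the energy by a step function of the overlap, up to a known factor.

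Several ingredients have precedents. A change of variables in the disorder was used to find peaks in \cite{DEZ}, and level sets were controlled by independent noise in \cite{CDD,DEZ}. The convexity of $\{\sigma^*=\sigma\}$ was exploited in \cite{El}. Large cavity fields were used in \cite{AL} to separate overlap levels in the limiting Gibbs measure. Our upper bound also needs approximate ultrametricity of all near maximizers, as predicted in \cite{FPV}, and for this we adapt the duplication argument of Panchenko \cite{Pan}.

\subsection{Open questions}

We keep $q$ and $\delta$ fixed. It would be interesting to know how fast they may depend on $N$. We also determine only the slope at $\eta=0$ of $N^{-1}\log\cN_N(\eta N,q)$, and not its limit for fixed $\eta$.

\subsection{Organization of the paper}

Section \ref{s2} contains what we need from the Parisi formula. Section \ref{s3} proves uniform estimates on near maximizers. Section \ref{s4} constructs the transformation, and Section \ref{s5} proves the three theorems.

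\section{Parisi formula}\label{s2}

Let $\mathcal U$ be the set of nonnegative, nondecreasing, right-continuous, integrable functions on $[0,1)$. By \cite[Theorem 1 and Corollary 2]{AC}, $M(h)=\min_{\gamma\in\mathcal U}\mathcal P(\gamma)$, where
\begin{equation}\label{par}
\mathcal P(\gamma)=\sup_u\Bigl\{\e\Bigl|h+\int_0^1\gamma\xi''u\,ds+\int_0^1\sqrt{\xi''}\,dW\Bigr|-\frac12\int_0^1\gamma\xi''\,\e u^2\,ds\Bigr\}-\frac12\int_0^1s\gamma\xi''\,ds .
\end{equation}
Here $W$ is a Brownian motion and $u$ is progressively measurable with $|u|\le1$. The minimizer $\gamma_h$ is unique and nonzero, $q_h=0$ exactly when $h=0$, and $M$ is differentiable on $\mathbb R$ with $M'(h)>0$ for $h>0$ \cite[Theorems 4 and 6, Section 3.2, Proposition 8, Lemma 4]{CHL}. These facts concern the variational problem on $[0,1]$ and do not depend on the parity of $\xi$; see also \cite{ACZ} and \cite[Section 6]{CGKLM}. The construction of the minimizer in \cite[Section 3]{AC} and Fatou's lemma give
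\begin{equation}\label{mass}
\int_0^1\xi'\gamma_h\,ds\le\sqrt{2\xi'(1)\log2}.
\end{equation}
From now on we write $\mu=\mu_h$ and $\gamma=\gamma_h$.

\begin{lemma}\label{pert}
Let $\zeta(s)=\sum_{k\in\mathcal K}z_ks^k$, where $\mathcal K\subset\{2,3,\dots\}$ is finite and $\zeta'(1)=0$. Let $H'_k$ be independent pure $k$-spin Hamiltonians, and let $\sigma_t$ maximize $H_N^h+t\sum_{k\in\mathcal K}H'_k$. For $t>0$, the variable $(tN)^{-1}\sum_kz_kH'_k(\sigma_t)$ converges in probability to a constant. This constant tends to $\int(\zeta(1)-\zeta)\,d\mu$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
Let $\xi_t=\xi+t^2\sum_{k\in\mathcal K}s^k$ have minimizer $\gamma^t$, and write $M[\,\cdot\,]$ for the limiting maximal energy of a mixture. For small $|r|$, $\tilde\xi=\xi_t+r\zeta$ is a mixture with $\tilde\xi'(1)=\xi_t'(1)$. Define $\tilde s(s)$ by $\tilde\xi'(\tilde s)=\xi_t'(s)$, and set $\tilde\gamma(\tilde s)=\gamma^t(s)$. By a time change, the supremum in \eqref{par} is the same for $(\tilde\xi,\tilde\gamma)$ and $(\xi_t,\gamma^t)$. The last integral becomes $\int\tilde s\gamma^t\xi_t''ds$, and $\partial_r\tilde s=-\zeta'(\tilde s)/\tilde\xi''(\tilde s)$ is bounded. Hence
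$$
M[\xi_t+r\zeta]\le M[\xi_t]+\frac r2\int_0^1\zeta'\gamma^t\,ds+o(r).
$$
Replace the coefficient $t$ of $H_k'$ by $t+rz_k$. Up to an $O(r^2)$ change of coefficients, this gives the mixture $\xi_t+2rt\zeta$, and it increases the maximum by at least $r\sum_kz_kH'_k(\sigma_t)$. Using both signs of $r$, we obtain convergence to $\int\zeta'\gamma^tds$.

For the limit in $t$ we argue as in \cite[Section 3]{AC}. By \eqref{mass}, along a subsequence $\gamma^t\to\bar\gamma\in\mathcal U$ almost everywhere, boundedly on compact subsets of $[0,1)$. Given a control $u$ and $a<1$, put $X=h+\int_0^a\bar\gamma\xi''u\,ds+\int_0^a\sqrt{\xi''}dW$. Using $u$ up to time $a$ and $\sign X$ afterwards gives
$$
M[\xi_t]\ge\e|X|-\frac12\int_0^a\bar\gamma\xi''(\e u^2+s)\,ds+\frac12\int_a^1\gamma^t\xi_t''(1-s)\,ds-o(1).
$$
Let $t\to0$, then $a\to1$, and optimize over $u$. We get
$$
M(h)\ge\mathcal P(\bar\gamma)+\frac12\lim_{a\to1}\limsup_{t\to0}\int_a^1\gamma^t\xi_t''(1-s)\,ds .
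$$
Thus $\bar\gamma=\gamma$ and the last limit vanishes. As $\zeta'(s)=O(1-s)$, it follows that $\int\zeta'\gamma^tds\to\int\zeta'\gamma\,ds=\int(\zeta(1)-\zeta)\,d\mu$.
\end{proof}

\section{Control of the near maximizers}\label{s3}

\subsection{Notation}

If $\xi$ is not even, let $H=H_N^h$ and fix an odd $p$ with $c_p\neq0$. If $\xi$ is even, let $H=H_N+hN|m_N|$ and fix any $p$ with $c_p\ne0$. In the even case $H(\sigma)=\max_\pm H_N^h(\pm\sigma)$, so the quantities in Theorems \ref{t1} and \ref{t3} are unchanged. In that case, sums over $\sigma$ and counts of peaks use one representative of each pair $\pm\sigma$. Put $\cI=[0,1]$ in the even case and $\cI=[-1,1]$ otherwise. The function $d=1-Q$ satisfies the triangle inequality. Define
$$
S(\eta)=\{\sigma:H(\sigma)\ge\max H-\eta N\},\qquad
\Gamma(\sigma,\tau)=\frac1N\max_{d(\sigma,\tau')\le d(\sigma,\tau)}\bigl(H(\tau')-H(\tau)\bigr).
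$$
When the arguments of $R,Q,d,\Gamma$ are omitted, they are $(\sigma,\tau)$. For $x\in\mathbb R^N$, write $\hat x=x/\sqrt N$ and $\|x\|=|\hat x|$. Let $\sigma^D$ be $\sigma$ with the spins in $D$ flipped, and let $\ell_i(\sigma)=(H_N(\sigma)-H_N(\sigma^{\{i\}}))/2$ be the local field.

We split the $p$-spin term as $c(H^1+H^2+H^3)$, where $c=|c_p|/\sqrt3$ and the $H^k$ are independent copies of $H_{N,p}$ with tensors $g^k$. If $g_i^k$ denotes the entries with first index $i$, then $H^k(\tau)=\sum_i\tau_i\la g_i^k,\hat\tau^{\otimes(p-1)}\ra$. We expand the remaining terms in the Walsh basis, where they have independent coefficients. Thus, for a finite-dimensional standard Gaussian vector $g$,
$$
H_N(\sigma)=\la g,J(\sigma)\ra,\qquad J_\alpha(\sigma)=w_\alpha\prod_{i\in A_\alpha}\sigma_i .
$$
Let $B_\alpha\supset A_\alpha$ be the set of indices of a tensor entry $\alpha$, and let $B_\alpha=A_\alpha$ for a Walsh coefficient. Counting index tuples gives, for distinct $i_1,\dots,i_k$,
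\begin{equation}\label{mom}
\sum_{\alpha:\,i_1,\dots,i_k\in B_\alpha}w_\alpha^2\le\xi^{(k)}(1)N^{1-k}.
\end{equation}

Constants $C$ depend only on $p,c,h$ and an upper bound for $\xi'(1)+\xi''(1)+\xi'''(1)$. Constants $K,L$ may depend on other fixed parameters, but not on $N$ or $\Delta$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ke^{-N/K}$. We may always assume that $N$ is large.

By \eqref{mom}, the linear map $g\mapsto(\ell_i(\sigma))_{i\le N}$ has norm at most $C$. Let $\cC$ be the convex set of $g$ for which $\max|H_N|\le CN$ and each $g^k$ has norm at most $C\sqrt N$ as a multilinear form. It holds w.o.p.\ by a net argument. The \emph{cells} $K_\sigma=\{g:\sigma\in S(0)\}$ are convex and form a partition up to null sets. Let $U_\sigma=2c^{-1}\sqrt N\hat\sigma^{\otimes p}$, placed in the block $g^3$. Then $\la U_\sigma,J(\tau)\ra=2NR^p$, and
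\begin{equation}\label{U}
\la U_\sigma,J(\tau)-J(\sigma)\ra\le-Nd,\qquad|U_\sigma|^2\le CN,\qquad|\la g,U_\sigma\ra|\le CN\ \text{ on }\cC.
\end{equation}

We use Gaussian concentration, the Sudakov--Fernique inequality and Sudakov's minoration freely \cite{Ver}. We also use that an $L$-Lipschitz function of a standard Gaussian vector \emph{conditioned on a convex set} deviates from its mean by $x$ with probability at most $2e^{-x^2/2L^2}$ \cite{Led}.

\subsection{Size of the level sets}

For $A\subset\Sigma_N$, let $\cW(A)=\e_z\max_{\sigma\in A}\la z,\hat\sigma\ra$ with $z$ standard Gaussian, and let $\cW(\emptyset)=0$. By Sudakov's minoration, $A$ is covered by $\exp(C\cW(A)^2/\delta^2)$ balls of $\|\cdot\|$-radius $\delta$.

\begin{lemma}\label{width}
For each $\eta>0$, w.o.p.\ $\cW(S(a))^2\le CaN$ for all $a\ge\eta$.
\end{lemma}

\begin{proof}
Let $H_N'$ be an independent copy of $H_N$. The variable $F_s=\e'\max(H+\sqrt sH_N')-\max H$ has mean at most $(\sqrt{1+s}-1)\e\max H_N\le CsN$, and it is $C\sqrt N$-Lipschitz in $g$. So w.o.p.\ $F_s\le CsN$ for the finitely many $s=2^k\eta\le2$. For $a\le1$, choose such an $s\in[a,2a]$. Then $\sqrt s\,\e'\max_{S(a)}H_N'\le F_s+aN\le CaN$.

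The increments of $H_N'/\sqrt N$ have variance at least $d/C$. The process $|\la z,\hat\sigma\ra|$ has constant mean and sub-Gaussian increments with respect to $\sqrt d$. Talagrand's comparison inequality \cite[Section 8.6]{Ver} therefore gives $\cW(A)\le C(1+N^{-1/2}\e'\max_AH_N')$, which proves the claim. The case $a>1$ is trivial.
\end{proof}

The next lemma transfers exponential estimates from the maximizer to all near maximizers. Its first part is Ekeland's principle \cite{Ek}.

\begin{lemma}\label{transfer}
Let $0<\theta<1$. For each $\sigma\in S(\theta^2)$ there is $\sigma'$ with $R(\sigma,\sigma')\ge1-\theta$ and $g+\theta U_{\sigma'}\in K_{\sigma'}$. For any events $F_\sigma\subset K_\sigma$,
$$
\sum_\sigma\p(g\in\cC,\ g+\theta U_\sigma\in F_\sigma)\le e^{C\theta N}\,\p\Bigl(\bigcup_\sigma F_\sigma\Bigr).
$$
Moreover, $\e[|S(\theta^2)|;\cC]\le2e^{o_\theta(1)N}$, where $o_\theta(1)\to0$ as $\theta\to0$.
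\end{lemma}

\begin{proof}
Let $\sigma'$ maximize $H-\theta Nd(\sigma,\cdot)$. Then $d(\sigma,\sigma')\le\theta$ and $H(\tau)-H(\sigma')\le\theta Nd(\sigma',\tau)$ for all $\tau$. Apply \eqref{U}, and choose the sign of $\sigma'$ in the even case. The second claim follows by comparing Gaussian densities, again using \eqref{U}. For the third, take $F_\sigma=K_\sigma$ and multiply by the volume of a Hamming ball.
\end{proof}

\subsection{Cavity estimates}

Fix $\rho\in(0,1/2)$, and put $j=\lceil\rho N\rceil$ and $y=y(\rho)=\sqrt{2\log(e/\rho)}$. There are at most $e^{jy^2/2}$ sets $I$ of $j$ sites. Let $\cF_I$ be generated by the $g_\alpha$ with $B_\alpha\cap I=\emptyset$. Call a centered Gaussian process $Y(\sigma,\tau)$ \emph{$L$-regular} if
$$
\e\bigl(Y(\sigma,\tau)-Y(\sigma',\tau')\bigr)^2\le L^2\Bigl(j\|\sigma-\sigma'\|^2+j\|\tau-\tau'\|^2+\sum_{i\in I}\bigl((\sigma_i-\sigma_i')^2+(\tau_i-\tau_i')^2\bigr)\Bigr).
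$$
By the Sudakov--Fernique inequality,
\begin{equation}\label{SF}
\e\max_{A\times A}Y\le2L\bigl(\sqrt j\,\cW(A)+j\bigr).
\end{equation}
From \eqref{mom}, $\sum_\alpha w_\alpha^2|B_\alpha\cap I|^2|B_\alpha\cap D|\le C(j|D|/N+|I\cap D|)$ for every set $D$. It follows that the processes
$$
H_I(\sigma):=\sum_{B_\alpha\cap I\ne\emptyset}g_\alpha J_\alpha(\sigma),\qquad\sum_{i\in I}\ell_i(\sigma),\qquad H_N(\tau)-H_N(\tau^I)
$$
are $C$-regular. They are independent of $\cF_I$ and have variance at most $Cj$.

\begin{lemma}\label{cavity}
$(i)$ There are $\cF_I$-measurable sets $S_I$ with $\cW(S_I)^2\le Cjy$ such that w.o.p.\ $S(\rho)\subset S_I$ for all $I$.

$(ii)$ Let $L\ge1\ge\kappa>0$. For each $I$, let $Y_I=Y_I'+Y_I''$. Suppose that $Y_I'$ is $L$-regular given $\cF_I$, and that $Y_I''$ is $L$-regular given a larger $\sigma$-field which determines $Y_I'$ and the index set of $Y''_I$. Suppose that their conditional variances are bounded by two constants with sum at most $\kappa^2j$. Then w.o.p.
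$$
Y_I(\sigma,\tau)\le j(\kappa y+CL\sqrt y)
$$
for all $I$ and all $(\sigma,\tau)\in S(\rho)^2$ in the index set.
\end{lemma}

\begin{proof}
$(i)$ Let $\bar H=\e\max H$. For integers $n\ge1$, the set $S_{I,n}=\{H-H_I\ge\bar H-n\}$ is $\cF_I$-measurable. By \eqref{SF} and concentration, outside an event of probability $e^{-jy^2-n}$,
$$
e_{I,n}:=\max_{S_{I,n}}|H_I|\le C\sqrt j\bigl(\cW(S_{I,n})+\sqrt n\bigr)+Cjy .
$$
So w.o.p.\ this holds for all $I$ and $n$, and also $|\max H-\bar H|\le j$. Then $S_{I,n}\subset S((n+j+e_{I,n})/N)$, and Lemma \ref{width} gives $\cW(S_{I,n})^2\le C(n+j+e_{I,n})$. Solving these two inequalities,
$$
\cW(S_{I,n})^2\le C(n+jy),\qquad e_{I,n}\le C(\sqrt{jn}+jy).
$$
Choose $n_0\ge6j$ of order $jy$ so that $e_{I,n}\le n/2$ for $n\ge n_0$. If $\sigma\in S_{I,n}\setminus S_{I,n-1}$ with $n>n_0$, then $H(\sigma)<\bar H+1-n/2<\bar H-2j$, so $\sigma\notin S(\rho)$. Take $S_I=S_{I,n_0}$ if this set obeys the width bound, and $S_I=\emptyset$ otherwise.

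$(ii)$ Apply \eqref{SF} and concentration conditionally, first to $Y''_I$ and then to $Y_I'$. For $\lambda>0$,
$$
\e\exp\Bigl(\lambda\max_{S_I\times S_I}Y_I\Bigr)\le\exp\bigl(\lambda CLj\sqrt y+\lambda^2\kappa^2j/2\bigr).
$$
Hence the maximum exceeds $CLj\sqrt y+\kappa j\sqrt{y^2+2}$ with probability at most $e^{-jy^2/2-j}$. Sum over $I$.
\end{proof}

Our first application shows that nearby competitors seldom flip a spin with a large local field. There is no additive error, which is what will allow us to take $\Delta$ of order one.

\begin{lemma}\label{stiff}
For each $A\ge1$ there is $r\in(0,1/4)$ with the following property. For every sufficiently large $x$ there is $\eta>0$ such that w.o.p., for all $\sigma\in S(\eta)$ and $|D|\le rN$,
$$
\#\{i\in D:\ell_i(\sigma)\ge x\}\le e^{-Ax^2}|D|+N\Gamma(\sigma,\sigma^D)/\eta .
$$
\end{lemma}

\begin{proof}
Set $\rho=e^{-7Ax^2}$, $\eta=\rho^2/2$ and $\tau=\sigma^D$. For $I\subset D$, consider
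$$
Y=2\sum_{i\in I}\ell_i(\sigma)+H_N(\tau)-H_N(\tau^I).
$$
The coefficient of $g_\alpha J_\alpha(\sigma)$ in $Y$ is at most $4|A_\alpha\cap I|$ in modulus, and it vanishes if $|A_\alpha\cap D|\le1$. So \eqref{mom} gives $\e Y^2\le C|I||D|/N$. If $\ell_i(\sigma)\ge x$ on $I$, then
\begin{equation}\label{Ylow}
Y\ge(2x-2h)|I|-\bigl(H(\tau^I)-H(\tau)\bigr).
\end{equation}

Suppose first that $|D|\le\rho N$. Extend $D$ to a set $D'$ of size $\lceil\rho N\rceil$. Covering $S_{D'}$ by balls of radius $\rho^{1/4}$ shows that $\log|S_{D'}|\le\rho^{1/3}N$ for small $\rho$. The variable $Y$ is independent of $\cF_{D'}$, and it exceeds $\rho^{1/7}|D|$ with probability at most $\exp(-\rho^{2/7}N/C)$. Since $2/7<1/3$, a union bound shows that w.o.p.\ $Y\le\rho^{1/7}|D|$ for all such $I,D$ and all $\sigma\in S(\rho)$. Now use \eqref{Ylow} and $H(\tau^I)-H(\tau)\le N\Gamma$.

Suppose next that $\rho N<|D|\le rN$. If $\tau\notin S(\rho^2)$, then $\Gamma\ge\eta$ and the claim is trivial. Otherwise apply Lemma \ref{cavity} at density $\rho^2$, for which $y\le6\sqrt Ax$. When $|I|=j=\lceil\rho^2N\rceil$, it gives $Y\le Cj(\sqrt r\,y+\sqrt y)$. This is at most $jx$ if $r$ is small in terms of $A$ and $x$ is large. But \eqref{Ylow} would give $Y\ge j(2x-2h-1)$. So at most $\rho^2N\le\rho|D|$ sites of $D$ have $\ell_i(\sigma)\ge x$.
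\end{proof}

\section{Establishing the shift of a peak}\label{s4}

This section proves our main tool.

\begin{proposition}\label{shift}
Let $b$ be continuous on $\cI$ and zero near $1$, and let $0<\eps\le1/2$. There exist $\eta,L>0$ with $L\eta\le\eps$, an event $G$ holding w.o.p., and for all $\sigma$ and $0\le\Delta\le\eta N$ an injective map $T_\sigma$ of the disorder, with the following properties.
\begin{itemize}
\item[$(i)$] Let $g\in G$ and $\sigma\in S(\eta)$, and let $H'$ be the Hamiltonian at $T_\sigma g$. For all $\tau$,
$$
\bigl|(H'-H)(\tau)-(H'-H)(\sigma)-\Delta(b(Q)-2\eps d)\bigr|\le\Delta(\eps d+L\Gamma).
$$
\item[$(ii)$] For every event $F\subset G\cap\{\sigma\in S(\eta)\}$,
$$
\p(T_\sigma F)\ge\exp\Bigl(\Delta\Bigl(\int b\,d\mu-C\eps\Bigr)\Bigr)\p(F).
$$
\end{itemize}
\end{proposition}

\subsection{Sites that detect the overlap}

A \emph{probe} consists of an index $k\in\{1,2\}$ and unit tensors $\psi_\sigma$ of order $p-1$. Write
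$$
\psi_\sigma(\tau)=\la\psi_\sigma,\hat\tau^{\otimes(p-1)}\ra,\qquad X_i(\sigma)=\sigma_i\la g_i^k,\psi_\sigma\ra .
$$
Given a density $\rho$, let $\bar X$ be $X$ with its entries truncated to $[-y,y]$, where $y=y(\rho)$. Let $\rho\pi(\sigma)$ be the Euclidean projection of $\bar X(\sigma)$ onto $\{a\in[0,1]^N:\sum_ia_i=\rho N\}$. The weights $\pi_i\in[0,1/\rho]$ have average one. They select the $\rho N$ largest entries in a Lipschitz manner.

We use two kinds of probes. The \emph{first probe} has $k=1$ and $\psi_\sigma=\hat\sigma^{\otimes(p-1)}$. Once its density $\rho_1$ is fixed, put $v_i=\pi_i(\sigma)\sigma_i$. The \emph{probe with threshold} $u\in(-1,1)$ has $k=2$ and $\psi_\sigma$ proportional to $(\sigma-uv)\otimes v^{\otimes(p-2)}$. Thus
\begin{equation}\label{psi}
\psi_\sigma(\tau)=Z^{-1}\bigl(R-uR(v,\tau)\bigr)R(v,\tau)^{p-2},\qquad 1-u\le Z\le2\rho_1^{1-p},
\end{equation}
where the bounds on $Z$ follow from $R(v,\sigma)=1$ and $|v_i|\le1/\rho_1$.

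In this subsection $L$ depends on the probe, but not on its density $\rho$. Both kinds satisfy
\begin{equation}\label{probe}
\psi_\sigma(\sigma)\ge1/L,\qquad|\psi_\sigma(\tau)-\psi_\sigma(\tau^D)|\le L|D|/N .
\end{equation}
On $\cC$, the tensor $\psi_\sigma$ is an $L$-Lipschitz function of $(\hat\sigma,g/\sqrt N)$, and this uses only the bound on $g^1$. The vectors $\bar X$ and $\pi$ are Lipschitz for $\|\cdot\|$, with constants that also depend on $\rho$. Indeed, these maps are composed of bounded multilinear maps, truncations, products of bounded coordinates, projections onto a convex set, and division by $Z$.

Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$ and $\chi'\le2$. Given a cutoff $x$, define
$$
\tilde\pi_i=\pi_i(\sigma)\chi(\ell_i(\sigma)-x),\qquad\phi_\sigma(\tau)=\frac1N\sum_i\tilde\pi_i\sigma_i\tau_i\in[-1,1].
$$

\begin{lemma}\label{read}
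Fix a probe and $\delta,\eps>0$. There exist $\rho,x,\eta>0$ such that w.o.p., for all $\sigma\in S(\eta)$,
\begin{equation}\label{r1}
\frac1N\sum_i\pi_i1\{\ell_i(\sigma)\le x+1\}\le\eps,
\end{equation}
and for all $\tau\in S(\eta)$ with $|\psi_\sigma(\tau)|\ge\delta$, writing $\iota=\sign\psi_\sigma(\tau)$,
\begin{equation}\label{r2}
\frac1N\sum_i\pi_i1\{\sigma_i\tau_i\ne\iota\}\le\eps,\qquad|\phi_\sigma(\tau)-\iota\phi_\sigma(\sigma)|\le\eps d+\Gamma/\eta .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\delta\le1/L$. Throughout, $\rho$ is sufficiently small and $\eta$ is chosen last.

\emph{Step 1: selected sites have $X_i(\sigma)\ge y-L$.} Fix $\sigma$, and condition on $g^1$ if $k=2$. Then $X_i=\la g,e_i\ra$ for orthonormal vectors $e_i$, and \eqref{probe} gives
$$
\la e_i,J(\tau)-J(\sigma)\ra=c\bigl(\sigma_i\tau_i\psi_\sigma(\tau)-\psi_\sigma(\sigma)\bigr)\le cLd .
$$
By \eqref{U}, $K_\sigma$ is stable under adding positive multiples of $f_i=e_i+cLU_\sigma/N$. Also $|f_i|\ge1$. Given $K_\sigma$ and the component of $g$ orthogonal to $f_i$, the remaining coordinate is a Gaussian restricted to an upper half-line. Hence, for a standard Gaussian $z$,
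$$
\p(\la g,f_i\ra\ge y-1\mid K_\sigma)\ge\p(z\ge y-1)\ge3\rho .
$$
The function $\sum_i\chi(\la g,f_i\ra-y+2)$ is $L\sqrt N$-Lipschitz. By concentration on the convex set $K_\sigma$, at least $2\rho N$ sites have $\la g,f_i\ra\ge y-2$, except with exponentially small conditional probability.

Now apply Lemma \ref{transfer} with $\theta$ small, noting that $X$ does not depend on $g^3$. W.o.p., each $\sigma\in S(\theta^2)$ has overlap at least $1-\theta$ with some $\sigma'$ for which $2\rho N$ sites satisfy $X_i(\sigma')\ge y-L$. Since $\bar X$ is Lipschitz, at least $\rho N$ sites satisfy $\bar X_i(\sigma)\ge y-L-1$. No site with $\bar X_i(\sigma)<y-L-2$ can then have positive weight. Otherwise one of the former sites would be unsaturated, and moving weight to it would bring $\rho\pi$ closer to $\bar X$. Enlarging $L$ proves the claim.

\emph{Step 2: few selected sites misbehave.} Let $|I|=j$ with $Lj/N\le\delta/2$. For $s\in(0,1)$, consider
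$$
Y^1=\sum_{i\in I}X_i(\sigma)+s\bigl(H_N(\tau)-H_N(\tau^I)\bigr),\qquad Y^2=\sum_{i\in I}X_i(\sigma)-s\sum_{i\in I}\ell_i(\sigma).
$$
Here $Y^1$ is indexed by the pairs with $\sigma_i\tau_i\psi_\sigma(\tau)\le-\delta$ for all $i\in I$. Treating $\psi_\sigma$ as fixed, \eqref{probe} gives
\begin{align*}
\operatorname{Cov}\Bigl(\sum_{I}X_i,\,H_N(\tau)-H_N(\tau^I)\Bigr)&=c\sum_{I}\sigma_i\tau_i\bigl(\psi_\sigma(\tau)+\psi_\sigma(\tau^I)\bigr)\le-c\delta j,\\
\operatorname{Cov}\Bigl(\sum_{I}X_i,\,\sum_I\ell_i\Bigr)&\ge cj\bigl(\psi_\sigma(\sigma)-Lj/N\bigr)\ge c\delta j/2 .
\end{align*}
We apply Lemma \ref{cavity}$(ii)$. If $k=1$, take $Y_I'=0$. If $k=2$, let $Y_I'$ be the contribution of $g^1$ to the term multiplied by $s$. The rest is $L$-regular given $\cF_I$ and $g^1$, provided that $g^1$ obeys its bound in $\cC$; otherwise we take the index set to be empty. In all cases the sum of the variance bounds is at most $j(1-c\delta s+Cs^2)$. Choose $s$ and $\kappa\in(0,1)$, independent of $\rho$, so that this is at most $j(1-\kappa)^2$.

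Take $j=\lceil\rho^{1+\kappa}N\rceil$. Since $y(\rho^{1+\kappa})\le\sqrt{1+\kappa}\,y$, w.o.p.
$$
Y^1,Y^2\le j\bigl((1-\kappa/2)y+L\sqrt y\bigr)
$$
for all $I$ and $\sigma,\tau\in S(\rho^{1+\kappa})$. Set $x=\kappa y/4$. If $I$ consisted of selected sites with $\sigma_i\tau_i\ne\iota$, Step 1 would give $Y^1\ge j(y-L-2h-1)$. If it consisted of selected sites with $\ell_i\le x+1$, it would give $Y^2\ge j(y-L-x-1)$. Both are impossible for large $y$. So the sums in \eqref{r1} and in the first part of \eqref{r2} are at most $\rho^\kappa$.

\emph{Step 3: the relative error.} Apply Lemma \ref{stiff} with $A=16/\kappa^2$, so that $e^{-Ax^2}\le\rho^2$. We may take its constant $r$, which does not depend on $\rho$, smaller than $\delta/L$. If $d>2r$, Step 2 bounds the error in the second part of \eqref{r2} by $2\rho^\kappa\le\eps d$. Otherwise, after changing the sign of $\tau$ in the even case, $\tau=\sigma^D$ with $|D|=Nd/2\le rN$. Then $\iota=1$ by \eqref{probe}, and Lemma \ref{stiff} gives
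$$
|\phi_\sigma(\tau)-\phi_\sigma(\sigma)|\le\frac2{\rho N}\#\{i\in D:\ell_i(\sigma)\ge x\}\le\rho d+\Gamma/\eta
$$
for small $\eta$.
\end{proof}

\subsection{Construction of the vector field}

Let $\mathcal B$ be the space of continuous $b$ on $\cI$ with $b(1)=0$ that are differentiable at $1$. Its norm is $\|b\|_*=\sup|b(s)|/(1-s)$. By \eqref{mass} and the monotonicity of $\gamma$, we have $|\int b\,d\mu|\le\|b\|_*\int\gamma\,ds\le C\|b\|_*$.

\begin{lemma}\label{field}
Let $b\in\mathcal B$ and $\eps>0$. There exist $\eta,L>0$ and vectors $V_\sigma(g)$ in the block $g^3$, with $|V_\sigma|^2\le LN$, such that for $|\lambda|\le\eta$ the map $g\mapsto g+\lambda V_\sigma(g)$ is a diffeomorphism of this block when the other coordinates are fixed. W.o.p., for all $\sigma\in S(\eta)$, its Jacobian is at least $e^{-\eps|\lambda|N}$ and
\begin{equation}\label{effect}
\bigl|N^{-1}\la V_\sigma,J(\tau)-J(\sigma)\ra-b(Q)\bigr|\le\eps d+L\Gamma\qquad\text{for all }\tau .
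\end{equation}
\end{lemma}

\begin{proof}
The $C^1$ functions that are constant near $0$ are dense in $\mathcal B$. Each has the form $b(s)=s^{p-1}F(s)-F(1)$, with $F=(b-b(0))/s^{p-1}\in C^1$. The map $F\mapsto b$ is continuous from $C^1$ to $\mathcal B$. So we may assume that $F(s)=\beta s+F_0(s)$, where $F_0$ is Lipschitz and constant on some interval $[1-2r,1]$. Constants $C_b$ may depend on $F$ and $r$.

Take an integer $n\ge1/r$ and put $\delta=1/(5n)$. Let $u_k$, $k\ge1$, be the multiples of $1/n$ in the interior of $\cI$ that are at most $1-r$. Set $\beta_k=(F_0(u_k)-F_0(u_k-1/n))/2$ and $\beta_0=F_0(1)-\sum_{k\ge1}\beta_k$. Then $\sum_{k\ge0}|\beta_k|\le C_b$, each $|\beta_k|$ with $k\ge1$ is at most $C_b\delta$, and
\begin{equation}\label{step}
\Bigl|\beta_0+\sum_{k\ge1}\beta_k\sign(s-u_k)-F_0(s)\Bigr|\le C_b\delta\qquad(s\in\cI).
\end{equation}

In the even case we may assume $R\ge0$. Apply Lemma \ref{read} to the first probe with parameters $(\delta^{p-1},\delta/2)$, and denote the resulting objects by $\tilde\pi^0,\phi^0$. For near maximizers with $|R|\ge\delta$ we have $\iota=1$, and so $|R(v,\tau)-1|\le\delta$. If also $|R-u_k|\ge2\delta$, then \eqref{psi} with $u=u_k$ has the sign of $R-u_k$ and modulus at least some $\delta'>0$. Apply Lemma \ref{read} to these probes with parameters $(\delta',\delta)$ to obtain $\tilde\pi^k,\phi^k$. Choose $\eta$ so that all conclusions hold on $S(2\eta)$.

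Let $e_i'$ be the orthonormal vectors defined by $\la g,e_i'\ra=\sigma_i\la g_i^3,\hat\sigma^{\otimes(p-1)}\ra$, and put
$$
V_\sigma=\frac1c\sum_i\omega_ie_i',\qquad\omega_i=\beta+\sum_{k\ge0}\beta_k\tilde\pi_i^k .
$$
Then $\la V_\sigma,J(\tau)\ra=NR^{p-1}\Psi(\tau)$, where $\Psi(\tau)=\beta R+\sum_k\beta_k\phi^k_\sigma(\tau)$. We have $|\Psi|\le C_b$, and \eqref{r1} gives $|\Psi(\sigma)-F(1)|\le C_b\delta$.

If $\tau\notin S(2\eta)$, then $\Gamma\ge\eta$ and \eqref{effect} holds for large $L$. For $\tau\in S(2\eta)$ there are three cases.
\begin{itemize}
\item If $|R|<\delta$, both $R^{p-1}\Psi(\tau)$ and $R^{p-1}F(R)$ are at most $C_b\delta$ in modulus, and $d\ge1/2$.
\item If $|R|\ge\delta$ and $d\ge r/2$, at most one threshold is within $2\delta$ of $R$. So \eqref{r1}, \eqref{r2} and \eqref{step} give $|\Psi(\tau)-F(R)|\le C_b\delta$.
\item If $d<r/2$, all the signs $\iota$ are positive and $F(R)-F(1)=\beta(R-1)$. So \eqref{r2} gives $|\Psi(\tau)-\Psi(\sigma)-F(R)+F(1)|\le C_b\delta d+L\Gamma$.
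\end{itemize}
In each case the left side of \eqref{effect} is at most $C_b\delta d+L\Gamma$.

Finally, $\omega_i$ depends on $g^3$ only through $\ell_i(\sigma)$. Hence the derivative of $V_\sigma$ in $g^3$ has operator norm at most $L$ everywhere. By \eqref{r1}, its trace norm is at most $C\sum_i|\partial\omega_i/\partial\ell_i|\le C_b\delta N$. For $|\lambda|\le1/(2L)$ the map is therefore a diffeomorphism, with Jacobian at least $e^{-2C_b\delta|\lambda|N}$. Taking $n$ large finishes the proof.
\end{proof}

\subsection{Determination of the cost}

\begin{lemma}\label{cost}
In Lemma \ref{field}, put $\Lambda_\sigma=\la g,V_\sigma\ra/N$ and $\bar\eps=\eps+|b'(1)|$. After decreasing $\eta$, w.o.p.
$$
\Bigl|\Lambda_\sigma+\int b\,d\mu\Bigr|\le C\bar\eps\qquad\text{for all }\sigma\in S(\eta).
$$
\end{lemma}

\begin{proof}
\emph{Step 1: all near maximizers give almost the same value.} The function $\Lambda_\sigma$ is $L/\sqrt N$-Lipschitz on $\cC$. For $\theta>0$, let $\Sigma'=\{\sigma:|m_N(\sigma)-M'(h)|\le\theta\}$ and fix $\sigma^0\in\Sigma'$. The event $F=\cC\cap\{\sigma^0\in S((1+4h)\theta)\}$ is convex. Let $\bar\Lambda$ be the conditional mean of $\Lambda_{\sigma^0}$ on $F$.

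Permutations and sign changes of the sites act orthogonally on $g$. They preserve $\cC$ and commute with the construction of $\Lambda$. Any $\sigma\in\Sigma'$ is carried to $\sigma^0$ by a permutation and at most $\theta N$ sign changes, which alter the field term by at most $2h\theta N$. Therefore
$$
\p\bigl(\cC,\ \sigma\in S(\theta),\ |\Lambda_\sigma-\bar\Lambda|>\eps\bigr)\le2e^{-\eps^2N/2L^2}\p(F).
$$
The size of $\Sigma'$ is at most $e^{o_\theta(1)N}$ times the size of the permutation orbit of $\sigma^0$. So Lemma \ref{transfer} gives $|\Sigma'|\p(F)\le2e^{o_\theta(1)N}$, and for small $\theta$ we may sum the last display over $\Sigma'$.

If $H_N^h(\sigma)\ge\max H_N^h-\eta N$, then for $\lambda>0$,
\begin{equation}\label{mag}
\pm\lambda m_N(\sigma)\le N^{-1}\bigl(\max H_N^{h\pm\lambda}-\max H_N^h\bigr)+\eta .
\end{equation}
Since $M$ is differentiable, w.o.p.\ all such $\sigma$ lie in $\Sigma'$ when $\eta$ is small. In the even case $\Lambda_{-\sigma}=\Lambda_\sigma$. Thus w.o.p.\ $|\Lambda_\sigma-\bar\Lambda|\le\eps$ on $S(\eta)$.

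\emph{Step 2: the value of $\bar\Lambda$.} The function $b+b'(1)(1-s)$ has zero slope at $1$. So it is a limit in $\mathcal B$ of smooth functions that are constant near $0$ and near $1$. Applying the Weierstrass theorem to their derivatives, we find $\zeta$ as in Lemma \ref{pert}, even if $\xi$ is even, with $\|b-\zeta+\zeta(1)\|_*\le\bar\eps$.

Consider the perturbed model of that lemma, and append the coefficients of the $H_k'$ to $g$. The thresholds, densities and cutoffs in Lemma \ref{field} depend only on $b$, $\eps$ and the constants $C$. So the same choices work for all small $t$. They produce a field $V^t_\sigma$, which differs from $V_\sigma$ only in that $\ell$ is replaced by $\ell+t\ell'$. Here $\ell'$ is the local field of $\sum_kH_k'$.

Let $U'_\sigma$ be the deterministic vector with $\la g,U'_\sigma\ra=t^{-1}\sum_kz_kH_k'(\sigma)$. Adding $U'_\sigma$ to $g$ adds $N\zeta(R)$ to the perturbed Hamiltonian. On the cell of $\sigma$, the quantity $N\Gamma$ is the depth of $\tau$ below the maximum. So by \eqref{U} and \eqref{effect}, for small $\lambda>0$ both maps
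$$
g\mapsto g\pm\lambda(V_\sigma^t-U_\sigma')+2\lambda\bar\eps U_\sigma
$$
send the part of this cell inside an event $G^t$, which holds w.o.p., into the same cell. The total measure of the images is at most one. Changing variables, with $\lambda$ small in terms of $t$ and the other parameters, we obtain
$$
\e\bigl[\exp\bigl(\mp\lambda\la g,V^t_{\sigma_t}-U'_{\sigma_t}\ra\bigr);G^t\bigr]\le e^{C\lambda\bar\eps N}.
$$
Hence w.o.p.\ $|\la g,V^t_{\sigma_t}-U'_{\sigma_t}\ra|\le C\bar\eps N$.

By concentration and a union bound, w.o.p.\ $\max_\sigma\|\ell'(\sigma)\|\le L$ and $\max|H_k'|\le LN$, with $L$ independent of $t$. Thus $|\la g,V^t_{\sigma_t}-V_{\sigma_t}\ra|\le LtN$, and $\sigma_t$ belongs to the set $S(Lt)$ of the original model. For small $t$, Step 1 and Lemma \ref{pert} now give $|\bar\Lambda-\int(\zeta(1)-\zeta)\,d\mu|\le C\bar\eps$ for all large $N$. The choice of $\zeta$ completes the proof.
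\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{shift}]
Apply Lemmas \ref{field} and \ref{cost} to $b(s)-2\eps(1-s)$, whose slope at $1$ is $2\eps$. Put $T_\sigma g=g+\lambda V_\sigma(g)$ with $\lambda=\Delta/N$, and decrease $\eta$ so that $L\eta\le\eps$. Then $(i)$ is \eqref{effect}. Part $(ii)$ follows by changing variables, since the ratio of the Gaussian densities is $\exp(-\Delta\Lambda_\sigma-\lambda^2|V_\sigma|^2/2)$.
\end{proof}

\section{Establishing the number of peaks}\label{s5}

Throughout this section $0<\Delta\le\eta N$, where $\eta$ is small in terms of the fixed parameters. Exceptional probabilities of size $Ke^{-N/K}$ are absorbed into $Ke^{-\Delta/K}$. For $g\in G\cap K_\sigma$, the depth $D(\tau)=H(\sigma)-H(\tau)$ equals $N\Gamma$. So Proposition \ref{shift}$(i)$ gives
\begin{equation}\label{star}
\Delta(b(Q)-3\eps d)-(1+\eps)D(\tau)\le H'(\tau)-H'(\sigma)\le\Delta(b(Q)-\eps d)-(1-\eps)D(\tau).
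\end{equation}

\subsection{Proof of Theorem \ref{t3}}

Let $a$ be continuous on $\cI$ and zero near $1$. Call $\sigma$ an \emph{$a$-peak} if
$$
H(\tau)-H(\sigma)\le\Delta(a(Q)+\eps d/2)\qquad\text{for all }\tau .
$$

\begin{lemma}\label{peaks}
For an event $G$ holding w.o.p., $\e[\#\{a\text{-peaks}\};G]\le\exp(\Delta(\int a\,d\mu+C\eps))$.
\end{lemma}

\begin{proof}
Use Proposition \ref{shift} with $b=-a$. Put $\lambda=\Delta/N$ and $L'=\|a\|_*+\eps$. An $a$-peak $\sigma$ lies in $S(2L'\lambda)$ and satisfies $N\Gamma\le H(\sigma)-H(\tau)+\Delta L'd$. Hence, on $G$ and for small $\lambda$,
\begin{align*}
H'(\tau)-H'(\sigma)&\le(1-\lambda L)\bigl(H(\tau)-H(\sigma)\bigr)-\Delta(a(Q)+\eps d)+\lambda LL'\Delta d\\
&\le(2\lambda LL'-\eps/2)\Delta d\le0 .
\end{align*}
So $T_\sigma$ maps $G\cap\{\sigma\text{ is an }a\text{-peak}\}$ into $K_\sigma$. Apply part $(ii)$ and sum over $\sigma$.
\end{proof}

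Let $\cO\subset\mathbb R$ be an open interval with $\sup\cO<1$. Choose $a$ with $-1_{\cO}\le a\le0$ and $\int a\,d\mu$ close to $-\mu(\cO)$. On the event below, $\sigma^*$ is an $a$-peak. So for any $\eps>0$,
\begin{equation}\label{gap}
\p\bigl(D(\tau)>\Delta\text{ whenever }Q(\sigma^*,\tau)\in\cO\bigr)\le e^{-(\mu(\cO)-\eps)\Delta}+Ke^{-N/K}.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{t3}]
Fix $\Delta>0$. By \eqref{gap} with $\cO=(-2,q)$, the probability that the gap exceeds $\Delta$ is at most $e^{-\gamma(q)\Delta}+o(1)$. Conversely, choose $b$ with $-1_{s\le q+\delta}\le b\le-1_{s\le q}$. By \eqref{star}, $T_\sigma(G\cap K_\sigma)$ lies in $K_\sigma$, and the gap exceeds $\Delta$ on it. Summing over $\sigma$ gives the lower bound $\p(G)e^{-(\gamma(q+\delta)+C\eps)\Delta}$. Let $N\to\infty$, and then $\delta,\eps\to0$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
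Let $\cO$ be an open interval with $\sup\cO<1$, and let $\eps>0$. With probability at least $1-Ke^{-\Delta/K}$, the set $S(\Delta/N)$ contains at least $e^{(\mu(\cO)-\eps)\Delta}$ configurations whose pairwise values of $Q$ lie in $\cO$.
\end{proposition}

\begin{proof}
We may assume that $\eps<\min(\mu(\cO),1/2)$. Choose an open interval $\cO'$ with $\mu(\cO')\ge\mu(\cO)-\eps$ and a continuous $b$ with $1_{\cO'}\le b\le1_{\cO}$. For $n>0$, let $F$ be the part of $G$ on which:
\begin{itemize}
\item some $\tau^0$ has $Q(\sigma^*,\tau^0)\in\cO'$ and $D(\tau^0)\le\eps\Delta$;
\item every family in $S((1+18\eps)\Delta/N)$ with pairwise $Q$ in $\cO$ has size at most $n$.
\end{itemize}
We claim that each point $g'$ lies in at most $n$ of the sets $T_\sigma(F\cap K_\sigma)$. Let $P$ be the set of $\sigma$ for which it does, and let $H'$ be the Hamiltonian at $g'$. If $\sigma,\tilde\sigma\in P$ are distinct and $H'(\tilde\sigma)\ge H'(\sigma)$, then \eqref{star} forces $b(Q(\sigma,\tilde\sigma))>0$. So the pairwise values of $Q$ on $P$ lie in $\cO$.

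Fix $\sigma\in P$, its preimage $g\in F\cap K_\sigma$, and the corresponding $\tau^0$. For $\tilde\sigma\in P$, apply the upper bound in \eqref{star} at $\tilde\sigma$ and then the lower bound at $\sigma$:
$$
H'(\tilde\sigma)\ge H'(\tau^0)-\Delta\ge H'(\sigma)-8\eps\Delta .
$$
The upper bound at $\sigma$ now shows that the depth of $\tilde\sigma$ for the disorder $g$ is at most $(1+8\eps)\Delta/(1-\eps)\le(1+18\eps)\Delta$. Since $g\in F$, we get $|P|\le n$, as claimed.

By Proposition \ref{shift}$(ii)$,
$$
e^{(\mu(\cO)-C\eps)\Delta}\,\p(F)\le\sum_\sigma\p\bigl(T_\sigma(F\cap K_\sigma)\bigr)\le n .
$$
Take $n=e^{(\mu(\cO)-C\eps-\eps)\Delta}$, so that $\p(F)\le e^{-\eps\Delta}$. By \eqref{gap}, the configuration $\tau^0$ exists with probability at least $1-Ke^{-\Delta/K}$. Rescaling $\Delta$ and $\eps$ finishes the proof.
\end{proof}

\subsection{Ultrametricity}

To pass from Lemma \ref{peaks} to arbitrary separated families, we need a zero temperature form of the duplication property in \cite{Pan}.

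\begin{lemma}\label{dup}
Let $n\ge1$, $\eta>0$ and $q_h<u<u+\delta<1$. There is $\eta'>0$ such that w.o.p.\ the following holds. Whenever $\sigma,\tau^1,\dots,\tau^n\in S(\eta')$ and $Q(\sigma,\tau^k)\le u$ for all $k$, some $\tilde\sigma\in S(\eta)$ satisfies
$$
Q(\sigma,\tilde\sigma)\le u+\delta,\qquad|m_N(\tilde\sigma)-m_N(\sigma)|\le\delta,\qquad\max_k|R(\tilde\sigma,\tau^k)-R(\sigma,\tau^k)|\le\delta .
$$
\end{lemma}

\begin{proof}
We first treat $\sigma=\sigma^*$. Take $1_{s\le u}\le b\le1_{s<u+\delta}$, a small $\eps$, and $\Delta=\lambda N$ with a small fixed $\lambda\le\eta/4$. Include in $G$ the conclusion of Lemma \ref{width} at level $\eps\lambda$. Let $F_\sigma$ be the part of $G\cap K_\sigma$ on which the assertion fails for $\sigma$ and some $\tau^1,\dots,\tau^n\in S(\eps\lambda)$. We call these $\tau^k$ witnesses.

Fix $g'$, let $P=\{\sigma:g'\in T_\sigma F_\sigma\}$, and choose witnesses for each member of $P$. As before, distinct members have $Q<u+\delta$. By \eqref{star}, each member $\sigma$ and its witnesses satisfy
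$$
\max H'\le H'(\sigma)+\Delta,\qquad H'(\tau^k)\ge H'(\sigma)+(1-8\eps)\Delta .
$$
Now fix $\sigma\in P$ with preimage $g$. The display shows that all members have $H'\ge H'(\sigma)-\Delta$, and that the witnesses of all members have $H'\ge H'(\sigma)+(1-16\eps)\Delta$. By \eqref{star}, for the disorder $g$ the members lie in $S(4\lambda)$ and the witnesses lie in $S(32\eps\lambda)$. So the witnesses are covered by $\exp(C\eps\Delta/\delta^2)$ balls of radius $\delta/4$.

Label each member by the balls containing its witnesses, and by intervals of length $\delta/2$ containing its magnetization and its overlaps with its witnesses. If two members had the same label, one would serve as $\tilde\sigma$ for the other. This contradicts the definition of $F_\sigma$. Hence $|P|\le(C/\delta)^{n+1}\exp(Cn\eps\Delta/\delta^2)$, and Proposition \ref{shift}$(ii)$ gives
$$
\sum_\sigma\p(F_\sigma)\le(C/\delta)^{n+1}\exp\bigl(-\lambda N(\gamma(u)-Cn\eps/\delta^2)\bigr).
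$$
Since $\gamma(u)>0$, this is exponentially small when $\eps$ is small.

For general $\sigma$, use this result with parameters $(u+\delta/4,\delta/4,\eta/2)$, and apply Lemma \ref{transfer} with $\theta$ small and $\eta'=\theta^2$. Passing from $(\sigma,g)$ to $(\sigma',g+\theta U_{\sigma'})$ changes overlaps and magnetizations by at most $\theta$, and energies by at most $2\theta N$. The assertion follows.
\end{proof}

\begin{proposition}\label{ultra}
Let $0<\eps<1$ and $\delta_0=\eps^2/36$. There is $\eta>0$ such that w.o.p., for all $\sigma,\tau,\tau'\in S(\eta)$:
\begin{itemize}
\item[$(i)$] If $R(\sigma,\tau)\ge q_h-\delta_0$, then $|m_N(\sigma)-m_N(\tau)|\le\eps$.
\item[$(ii)$] If $Q(\sigma,\tau)\ge Q(\sigma,\tau')\ge q_h$, then $Q(\tau,\tau')\ge Q(\sigma,\tau')-\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
In $(ii)$ we may assume that $Q(\tau,\tau')\le Q(\sigma,\tau)=R(\sigma,\tau)$. In $(i)$ we ignore $\tau'$. Put $a=R(\sigma,\tau)$. If $a\ge1-\eps^2/2$, then $\|\sigma-\tau\|\le\eps$ and both claims follow. Otherwise choose $u$ in a fixed finite grid with $\max(|a|,q_h)<u\le a+3\delta_0$.

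Apply Lemma \ref{dup} $n$ times to $\sigma$ and then $n$ times to $\tau$, each time against all other configurations obtained so far. Increase the threshold by $\delta$ at each step, and choose the depths backwards from the last step. Copies of the same configuration then have overlap at most $u+2n\delta$, while a copy of $\sigma$ and a copy of $\tau$ have overlap at least $a-2\delta$. The averages $\bar\sigma,\bar\tau$ of the two groups of copies satisfy
$$
\|\bar\sigma-\bar\tau\|^2\le2/n+2(u+2n\delta)-2(a-2\delta)\le\eps^2/4
$$
for $n$ large and $\delta$ small. Their magnetizations and their overlaps with $\tau'$ are within $\delta$ of those of $\sigma$ and $\tau$. The Cauchy--Schwarz inequality gives both claims.
\end{proof}

\subsection{Proofs of Theorems \ref{t1} and \ref{t2}}

\begin{proof}[\bf Proof of Theorem \ref{t1}]
The lower bound is Proposition \ref{lower} with $\cO=(-2,q)$.

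For the upper bound, assume $\eps\le1/2$. Choose $\delta>0$ with $q+4\delta<1$ and $\gamma(q+4\delta)\le\gamma(q)+\eps$. Take a continuous $a$ with $1_{s\le q+3\delta}\le a\le1_{s\le q+4\delta}$ and an integer $k\ge8/(\eps\delta)$. We work on the event of Proposition \ref{ultra} with accuracy $\delta/k$, and attach an $a$-peak to each $\sigma\in S(\Delta/N)$.

For $0\le j\le k$, let $M_j$ be the maximum of $H$ on $\{Q(\sigma,\cdot)\ge q+\delta+j\delta/k\}$. Since $M_0-M_k\le\Delta$, some $j<k$ has $M_j-M_{j+1}\le\Delta/k$. Let $\sigma^1$ attain $M_{j+1}$, and put $B=\{Q(\sigma^1,\cdot)\ge q+2\delta\}$. By Proposition \ref{ultra}$(ii)$, every element of $B\cap S(\Delta/N)$ competes in the definition of $M_j$. Thus $H\le H(\sigma^1)+\Delta/k$ on $B$.

Let $\sigma^2$ maximize $H-(\eps\Delta/2)\,d(\sigma^1,\cdot)$ on $B$. Then $H(\sigma^2)\ge H(\sigma)$ and $d(\sigma^1,\sigma^2)\le2/(k\eps)\le\delta/4$. If $Q(\sigma^2,\tau)\ge q+3\delta$, then $\tau\in B$, and so $H(\tau)-H(\sigma^2)\le(\eps\Delta/2)\,d(\sigma^2,\tau)$. For all other $\tau$ we have $H(\tau)-H(\sigma^2)\le\Delta$. Hence $\sigma^2$ is an $a$-peak, and $Q(\sigma,\sigma^2)\ge q+3\delta/4$.

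By Proposition \ref{ultra}$(ii)$, two configurations attached to the same peak have $Q\ge q+3\delta/4-\delta/k>q$. So $\cN_N(\Delta,q)$ is at most the number of $a$-peaks. Lemma \ref{peaks} and Markov's inequality give
$$
\p\bigl(\log\cN_N(\Delta,q)>(\gamma(q)+C\eps)\Delta\bigr)\le e^{-\eps\Delta}+Ke^{-N/K}.
$$
Replacing $\eps$ by $\eps/C$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t2}]
Apply Proposition \ref{lower} with $\cO=(q_h-\delta_0,q_h+\delta)$, where $0<\delta_0\le\delta$. In the even case, choose the sign of each configuration so that $H=H_N^h$ there. This gives $(i)$ and $(ii)$. Property $(iii)$ follows for small $\eta$ from \eqref{mag} and the concentration of the maximal energy.

Property $(iv)$ is immediate unless $\xi$ is even and $h>0$. In that case we must exclude $R(\sigma,-\tau)\in\cO$. By \eqref{mag}, the magnetizations of $\sigma$ and $-\tau$ differ by more than $M'(h)>0$ when $\eta$ is small. So Proposition \ref{ultra}$(i)$ excludes this possibility when $\delta_0$ is small.
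\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} P. M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442, 2026.
\bibitem{AC} A. Auffinger and W.-K. Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45, 2017. arXiv:1606.05335.
\bibitem{AC2} A. Auffinger and W.-K. Chen. On the energy landscape of spherical spin glasses. \emph{Adv. Math.} 330, 2018.
\bibitem{ACZ} A. Auffinger, W.-K. Chen and Q. Zeng. The SK model is infinite step replica symmetry breaking at zero temperature. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{Ch} S. Chatterjee. Disorder chaos and multiple valleys in spin glasses. arXiv:0907.3381, 2009.
\bibitem{CDD} S. Chatterjee, A. Dembo and J. Ding. On level sets of Gaussian fields. arXiv:1310.5175, 2013.
\bibitem{CGKLM} H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine and J.-C. Mourrat. One-sided large deviations for the ground-state energy of spin glasses. arXiv:2603.06368, 2026.
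\bibitem{CHL} W.-K. Chen, M. Handschy and G. Lerman. On the energy landscape of the mixed even $p$-spin model. \emph{Probab. Theory Related Fields} 171, 2018. arXiv:1609.04368.
\bibitem{CPS} W.-K. Chen, D. Panchenko and E. Subag. The generalized TAP free energy II. \emph{Comm. Math. Phys.} 381, 2021.
\bibitem{DEZ} J. Ding, R. Eldan and A. Zhai. On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Ann. Probab.} 43, 2015.
\bibitem{Ek} I. Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.} 47, 1974.
\bibitem{El} R. Eldan. A simple approach to chaos for $p$-spin models. \emph{J. Stat. Phys.} 181, 2020.
\bibitem{FPV} S. Franz, G. Parisi and M. A. Virasoro. Free-energy cost for ultrametricity violations in spin glasses. \emph{Europhys. Lett.} 22, 1993.
\bibitem{Led} M. Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.
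\bibitem{MPV} M. M\'ezard, G. Parisi and M. A. Virasoro. \emph{Spin Glass Theory and Beyond}. World Scientific, 1987.
\bibitem{Pan} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177, 2013.
\bibitem{SZ} E. Subag and O. Zeitouni. The extremal process of critical points of the pure $p$-spin spherical spin glass model. \emph{Probab. Theory Related Fields} 168, 2017.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}

\end{document}
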